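\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}

\title[Torsion cohomology of division algebras]{Torsion cohomology of division algebras and Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{conj}[subsection]{Conjecture}
\newtheorem*{quest}{Question}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\NN}{\mathbf{N}}
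\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\Sat}{\mathcal{S}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Cor}{\mathrm{Cor}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\wt}{\widetilde}

\begin{document}

\begin{abstract}
Let $B$ be a central simple algebra over a totally real or CM field.
We attach Galois representations to all Hecke eigenclasses in the mod $p$ cohomology of $B^\times$, provided that the prime-to-$p$ part of the Brauer class of $B$ admits a positive involution.
This extends Scholze's theorem from $\GL_n$ to a large class of its inner forms, including forms that give cocompact lattices in $\SL_n(\C)$ for every $n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper attaches Galois representations to torsion classes on arithmetic manifolds that come from division algebras. Such manifolds are compact, and they are rarely algebraic varieties. The guiding expectation is that
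\begin{quote}
{\em a mod $p$ Hecke eigenclass has a Galois representation, whichever inner form of $\GL_n$ it lives on.}
\end{quote}

To make this precise, let $F$ be a totally real or CM field, with complex conjugation $c$ and maximal totally real subfield $F^+$. Let $B$ be a central simple $F$-algebra of degree $n$, and let $X(K)$ be the arithmetic manifold of level $K$ associated to $B^\times$. Fix a prime $p$ and put $k=\overline{\F}_p$. Let $S$ be a finite set of rational primes, containing $p$ and all primes at which $F$, $B$ or $K$ is ramified. For a finite place $w$ of $F$ not above $S$, of norm $q_w$, we have the usual Hecke operators $T_{w,j}$ (see \S\ref{notation}) and the polynomial
$$P_w(X)=\sum_{j=0}^n(-1)^jq_w^{j(j-1)/2}\,T_{w,j}X^{n-j}.$$

\begin{conj}\label{conj}
Let $\lambda$ be a system of Hecke eigenvalues occurring in $H^*(X(K),k)$. Then there is a continuous semisimple representation $\rho:\Gal(\overline F/F)\to\GL_n(k)$, unramified outside $S$, such that $\det(X-\rho(\Frob_w))=\lambda(P_w(X))$ for every $w$ not above $S$.
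\end{conj}

For $B=M_n(F)$ the conjecture goes back to Ash \cite{Ash} and is a theorem of Scholze \cite{Scholze}. For quaternion algebras over imaginary quadratic fields it belongs to the conjectural picture of Calegari and Venkatesh \cite{CV}. In characteristic zero one passes from $B^\times$ to $\GL_n$ by the Jacquet--Langlands correspondence. For torsion classes that correspondence is itself conjectural, so the split case does not give the others.

Write $[B]=[D]+\beta$ in the Brauer group of $F$, where $D$ is a division algebra of degree prime to $p$ and $\beta$ has $p$-power order. An involution $*$ of $D$ is {\em positive} if $\mathrm{Tr}_{D/\Q}(xx^*)>0$ for all $x\neq0$. Our main result is the following.

\begin{thm}\label{main}
Conjecture \ref{conj} holds for $B$ and $p$ whenever $D$ admits a positive involution, that is, whenever
\begin{itemize}
\item[(i)] $F$ is CM and $\Cor_{F/F^+}[B]$ is killed by a power of $p$; or
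\item[(ii)] $F$ is totally real and $D$ is either $F$, a totally indefinite quaternion algebra, or a totally definite quaternion algebra.
\end{itemize}
\end{thm}

The equivalence of the two formulations is Albert's classification; see \cite[Theorem 3.1]{KMRT} and \cite[\S21]{Mumford}. Nothing is assumed about the level, the cohomological degree or the eigensystem. The proof is given in \S\ref{sec:proof}, from results established in \S\S\ref{sec:boundary}--\ref{sec:smith}.

Here are two special cases. If $n$ is a power of $p$ then $D=F$, and the conjecture holds for {\em every inner form} of $\GL_n$ over $F$. If $F$ is CM and $B$ has an involution of the second kind, then it holds for {\em every prime} $p$. The latter condition says that $B$ splits at the places fixed by $c$, and that $\mathrm{inv}_wB+\mathrm{inv}_{cw}B=0$ at the others. Over an imaginary quadratic field there are such division algebras of every degree $n$, and they give cocompact lattices in $\SL_n(\C)$. For $n=2$ they are the division algebras $B_0\otimes F$, with $B_0$ a quaternion algebra over $\Q$. The corresponding closed hyperbolic $3$-manifolds are those that contain totally geodesic surfaces; the rational homology spheres of Calegari and Dunfield \cite{CD} come from an algebra of this kind.

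Torsion is plentiful on these $3$-manifolds. Bergeron and Venkatesh \cite{BV} showed that, for strongly acyclic coefficient systems, it grows exponentially with the volume, while there is no cohomology in characteristic zero at all. Such a coefficient system becomes trivial modulo $p$ on a congruence cover, so Theorem \ref{main} applies to all the eigensystems that arise from it.

We also obtain a potential form of the torsion Jacquet--Langlands correspondence. Qian \cite[Theorem 1.1]{Qian} has proved that, for $n\geq2$, any continuous semisimple $n$-dimensional mod $p$ representation of the Galois group of a CM field becomes automorphic over a finite CM extension. Applied to $\rho$, this gives:

\begin{cor}
In case {\rm(i)}, with $n\geq2$, there are a finite CM extension $F'/F$ and a regular algebraic cuspidal representation $\Pi$ of $\GL_n(\A_{F'})$ with the following property. For almost all places $w$ of $F$ that split completely in $F'$, and all $w'\mid w$, the eigenvalue of $T_{w',j}$ on $\Pi$ reduces to $\lambda(T_{w,j})$ modulo a fixed prime above $p$.
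\end{cor}

The two summands of $[B]$ call for different methods.

For $[D]$ we follow the strategy suggested by Clozel, and carried out for $\GL_n$ by Harris, Lan, Taylor and Thorne \cite{HLTT} and by Scholze \cite{Scholze}; see also Newton and Thorne \cite{NT}. A positive involution makes $B^\times$ a Levi subgroup of a group of Hermitian type, so that $X(K)$ appears in the boundary of a Shimura variety. That group is no longer quasi-split. However, Scholze's theorem on completed cohomology holds for all Shimura varieties of Hodge type, and Shin \cite{Shin} has established weak transfer for classical groups that need not be quasi-split. Shin's theorem assumes the weighted fundamental lemma, which has since been proved in a preprint of Halleck-Dub\'e \cite{HD}. These are the deep inputs to the paper, and we state them in \S\ref{inputs}.

For $\beta$ there is in general no Shimura variety. We remove $\beta$ instead, by successive base changes of degree $p$. These exist for mod $p$ classes by Smith theory, as Treumann and Venkatesh \cite{TV} showed. The resulting Galois representations are then patched back down to $F$.

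\subsection{The role of the involution}
We do not prove Conjecture \ref{conj} for all $B$. When $F$ is CM, the obstruction to our argument is the prime-to-$p$ part of $\Cor_{F/F^+}[B]$, and this survives in any extension of $F^+$ of $p$-power degree. The simplest case left untreated is the following.

\begin{quest}
Let $F$ be imaginary quadratic, and let $B$ be a quaternion algebra ramified at exactly two places, of different residue characteristics. Does Conjecture \ref{conj} hold for odd $p$?
\end{quest}

\section{Doubled eigensystems and the proof of Theorem \ref{main}}\label{sec:proof}

We set up notation, state the four ingredients of the proof, and then assemble them.

\subsection{Eigensystems}\label{notation}
Let $\G=\mathrm{Res}_{F/\Q}B^\times$, and fix a maximal order $\OO_B$. Let $S$ be a finite set of primes containing $p$ and those at which $F$ or $B$ ramifies. We write $w\nmid S$ for a finite place not above $S$, and for such $w$ we identify $\OO_{B,w}$ with $M_n(\OO_w)$. A {\em level} is a neat compact open subgroup $K=\prod_qK_q$ of $\G(\A_f)$ with $K_q=(\OO_B\otimes\Z_q)^\times$ for $q\notin S$. With $K_\infty$ a maximal compact subgroup of $\G(\R)$, we put
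$$\XX=\G(\R)/K_\infty\R_{>0},\qquad X(K)=\G(\Q)\backslash\big(\XX\times\G(\A_f)/K\big).$$
Cohomology has coefficients in $k$ unless otherwise indicated, and $H^*_!$ denotes the image of $H^*_c$ in $H^*$.

Let $\TT$ be the spherical Hecke algebra away from $S$, with coefficients in $\Z_p$. It is generated by the $T_{w,j}$ and the $T_{w,n}^{-1}$. Here $T_{w,j}$ is the double coset of $\diag(\varpi_w,\dots,\varpi_w,1,\dots,1)$, with $j$ entries equal to a uniformizer $\varpi_w$. A homomorphism $\lambda:\TT\to k$ {\em occurs} in a module if it has an eigenvector there. All our modules are unions of finite-dimensional submodules, so a character that occurs in a subquotient occurs in the module itself.

An {\em eigensystem} is a $\lambda$ that occurs in $H^*(X(K))$ for some level $K$. It is {\em interior} if it occurs in $H^*_!(X(K))$ for all sufficiently small levels. Let $A_w(\lambda)$ be the multiset of roots of $\lambda(P_w)$; these lie in $k^\times$.

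We write $G_F=\Gal(\overline F/F)$. Galois representations are continuous, and $\Frob_w$ is a geometric Frobenius. Thus the mod $p$ cyclotomic character $\epsilon$ sends $\Frob_w$ to $q_w^{-1}$. We call $\lambda$ {\em Galois} if it satisfies the conclusion of Conjecture \ref{conj}.

\subsection{Doubles}\label{doubles}
Suppose that $B$ has a positive involution. There are three cases, to which we attach the following data:
$$\begin{array}{llccc}
&&e&h&C_w\\ \hline
\text{(U)}&F\text{ is CM}&n&2n-1&\emptyset\\
\text{(Sp)}&F\text{ is totally real, }B\text{ split at infinity}&n+1&2n&\{q_w^n\}\\
\text{(O)}&F\text{ is totally real, }B\text{ ramified at all real places}&n-1&2n-2&\emptyset
\end{array}$$
In each case $h=n+e-1$. A {\em double} of $\lambda$ is a semisimple representation of $G_F$ over $k$, unramified outside $S$, on which $\Frob_w$ has eigenvalues
\begin{equation}\label{double}
A_w(\lambda)\ \sqcup\ q_w^h\,A_{cw}(\lambda)^{-1}\ \sqcup\ C_w\qquad(w\nmid S).
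\end{equation}
A Galois eigensystem has a double, namely $\rho\oplus(\rho^c)^\vee\epsilon^{-h}$, with an extra summand $\epsilon^{-n}$ in case (Sp).

\subsection{First ingredient}
Let $B=M_m(D)$, and suppose that Conjecture \ref{conj} holds for $M_{m'}(D)$ whenever $m'<m$. Then every eigensystem is Galois or interior. This is Proposition \ref{first}.

\subsection{Second ingredient}
Suppose that $B$ has a positive involution and is not a totally definite quaternion algebra, and that $S\neq\{p\}$. Then every interior eigensystem has a double. This is Proposition \ref{second}.

\subsection{Third ingredient}
If $\lambda$ and its twists by Dirichlet characters have doubles, then $\lambda$ is Galois. This is Proposition \ref{third}.

\subsection{Fourth ingredient}\label{admissible}
Call an extension $F'/F$ {\em admissible} if it is cyclic of degree $p$, if $F'$ is totally real or CM, and if no place at which $\beta$ ramifies splits in $F'$. If Conjecture \ref{conj} holds for $B\otimes_FF'$ for all admissible $F'$, then it holds for $B$. This is Proposition \ref{fourth}.

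\subsection{Conclusion}
Suppose first that $\beta=0$. Then $B=M_m(D)$ has the positive involution $x\mapsto{}^tx^*$, and we argue by induction on $m$. We may assume $S\neq\{p\}$. Otherwise we add to $S$ either of two auxiliary primes, and the two representations so obtained are isomorphic, by the Chebotarev and Brauer--Nesbitt theorems.

If $B$ is not a totally definite quaternion algebra, the first two ingredients show that every eigensystem has a double, for $S$ and for any larger set. By the third, every eigensystem is Galois.

The case of a totally definite quaternion algebra is classical. If $\gamma\in B^\times$ lies in a conjugate of $K$, then $\gamma/\bar\gamma$ is a root of unity, so $\gamma$ is central by neatness. Hence, with $U=F^\times\cap K$, the group $B^\times/U$ acts freely on $\G(\A_f)/K$, and $H^j(X(K))=H^0(X(K))\otimes H^j(U)$ as Hecke modules. So $\lambda$ occurs in degree $0$, and it lifts to characteristic zero by the Deligne--Serre lemma. The lift comes from a Hecke character or, by Jacquet--Langlands, from a Hilbert cusp form of parallel weight two. In either case it has a Galois representation.

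In general we use induction on the order of $\beta$, for all fields $F$ at once. Let $\beta\neq0$, and let $F'$ be admissible. Restriction to $F'$ multiplies each nonzero local invariant of $\beta$ by $p$, and so lowers the order of $\beta$. The prime-to-$p$ part of $[B\otimes_FF']$ is the class of the division algebra $D\otimes_FF'$, which has the positive involution $*\otimes c$. By induction the conjecture holds for $B\otimes_FF'$, and the fourth ingredient gives it for $B$. \qed

\section{The boundary of an arithmetic manifold}\label{sec:boundary}

The material of this section is standard when $B$ is split; compare \cite[\S V.2]{Scholze} and \cite[\S\S3--4]{NT}. We give the arguments in a form that also covers the groups of \S\ref{sec:shimura}.

\subsection{Group cohomology}
Let $\HH$ be a connected linear algebraic group over $\Q$. Fix compact open subgroups $K_q$ for $q\notin S$; a level is then a neat compact open product $K=\prod_qK_q$ with these components outside $S$. Write $\Fun(\Omega)$ for the space of all functions $\Omega\to k$, and set
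$$H^*(\HH,K)=H^*\big(\HH(\Q),\Fun(\HH(\A_f)/K)\big).$$
This is the cohomology of the arithmetic manifold of level $K$ associated to $\HH$. In particular it is finite-dimensional, and $H^*(\G,K)=H^*(X(K))$. A Hecke operator $t$ acts through the coefficient module, by $(tf)(x)=\sum_{gK}t(g)f(xg)$.

\begin{lem}\label{level}
A character of the Hecke algebra away from $S$ that occurs in $H^*(\HH,K)$ occurs at all sufficiently small levels, and in $\varinjlim_{K'_p}H^*(\HH,K'_pK^p)$. The same holds for compactly supported cohomology.
\end{lem}

\begin{proof}
For $K'$ normal in $K$, the Hochschild--Serre spectral sequence
$$H^a(K/K',H^b(\HH,K'))\Rightarrow H^{a+b}(\HH,K)$$
is Hecke equivariant. So the character occurs at level $K'$. The direct limit of these spectral sequences over $K'_p$ gives the second assertion.

Now choose $K'$ normal in $K$, with $K'_q$ a pro-$q$ group for each $q\in S$. Any level $K''\subset K'$ is reached from $K'$ in two stages. Shrinking at the primes $q\neq p$ gives a covering of degree prime to $p$, under which pullback is injective. Shrinking at $p$ can be done along a subnormal chain, because $K'_p$ is a pro-$p$ group. The argument with compact supports is identical.
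\end{proof}

\subsection{Boundary strata}\label{strata}
Let $\HH$ be reductive, and let $\PP=\MM\NN$ be a rational parabolic subgroup. Suppose that, for $q\notin S$, the group $K_q$ is hyperspecial and in good position:
$$\HH(\Q_q)=\PP(\Q_q)K_q,\qquad K_q\cap\PP(\Q_q)=(K_q\cap\MM(\Q_q))(K_q\cap\NN(\Q_q)).$$
The unnormalized Satake transform $\Sat t(m)=\int_{\NN}t(mu)\,du$, where $K_q\cap\NN(\Q_q)$ has volume $1$, maps the Hecke algebra of $\HH$ to that of $\MM$. It describes the action of $t$ on the spherical vector of an unnormalized induced representation.

The stratum of the Borel--Serre boundary \cite{BS} that corresponds to $\PP$ has cohomology
\begin{equation}\label{stratum}
H^*\big(\PP(\Q),\Fun(\HH(\A_f)/K)\big)=\bigoplus_gH^*\big(\PP,\PP(\A_f)\cap gKg^{-1}\big).
\end{equation}
Here $g$ runs through finitely many representatives of $\PP(\A_f)\backslash\HH(\A_f)/K$, which we take to be trivial outside $S$. By the Iwasawa decomposition, a Hecke operator $t$ acts on each summand through its restriction to $\PP$.

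\begin{lem}\label{inflation}
Let $K_P$ be a level for $\PP$, with image $K_M$ in $\MM(\A_f)$. The inflation map $H^*(\MM,K_M)\to H^*(\PP,K_P)$ intertwines $\Sat t$ with $t$. Every character that occurs in \eqref{stratum} has the form $\mu\circ\Sat$, where $\mu$ occurs in the cohomology of $\MM$ at some level.
\end{lem}

\begin{proof}
The first assertion already holds on the coefficient modules, by the definition of $\Sat$. For the second, by Lemma \ref{level}, it is enough to show that inflation becomes an isomorphism in the direct limit over the levels at $p$.

Inflation is pullback along a fibration whose fibres are nilmanifolds $\Gamma_N\backslash\NN(\R)$. As the level at $p$ shrinks through normal subgroups, $\Gamma_N$ is replaced by subgroups $\Gamma_N'$ that define the $p$-adic topology on each graded piece of a central series. Hence $\varinjlim H^j(\Gamma'_N,k)=0$ for $j>0$: by Hochschild--Serre this reduces to $\varinjlim_aH^1(p^a\Z,k)=0$. The Leray spectral sequence finishes the proof.
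\end{proof}

\begin{prop}\label{first}
Let $B=M_m(D)$, and suppose that Conjecture \ref{conj} holds for $M_{m'}(D)$ whenever $m'<m$. Then every eigensystem $\lambda$ is Galois or interior.
\end{prop}

\begin{proof}
Suppose that $\lambda$ is not interior. By Lemma \ref{level} there is a level at which it occurs in $H^*(X(K))/H^*_!(X(K))$, and hence in the cohomology of the Borel--Serre boundary. Cover the boundary by its closed maximal faces. The Mayer--Vietoris spectral sequence of this cover is Hecke equivariant, and its $E_1$-terms are sums of the groups \eqref{stratum} for proper standard parabolic subgroups.

By Lemma \ref{inflation} we therefore have $\lambda=\mu\circ\Sat$, for a block upper triangular parabolic with Levi subgroup $\prod_{i=1}^r\GL_{m_i}(D)$, where $r\geq2$. By Lemma \ref{level} and the K\"unneth formula, $\mu$ is a tensor product of eigensystems $\mu_i$ for the factors. These have Galois representations $\rho_i$, of dimension $n_i$ say. Computing Satake parameters of the induced representation gives
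$$A_w(\lambda)=\bigsqcup_i\,q_w^{\,n_{i+1}+\dots+n_r}A_w(\mu_i).$$
So we may take $\rho=\bigoplus_i\rho_i\otimes\epsilon^{-(n_{i+1}+\dots+n_r)}$.
\end{proof}

\section{The Shimura variety of a positive involution}\label{sec:shimura}

Throughout this section $B$ has a positive involution $*$ and is not a totally definite quaternion algebra, and $S\neq\{p\}$. Our goal is:

\begin{prop}\label{second}
Every interior eigensystem has a double.
\end{prop}

\subsection{The doubled group}
Put $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Let $\wt\G$ be the identity component of the $\Q$-group
$$\{g\in\GL_2(B):\ {}^tg^*Jg=J\}.$$
It is the restriction of scalars from $F^+$ of an inner form of $\mathrm U(n,n)$, $\Sp_{2n}$ or $\mathrm{SO}_{2n}$, in cases (U), (Sp) and (O) respectively. The group $\wt\G(\R)$ is correspondingly a power of $\mathrm U(n,n)$, $\Sp_{2n}(\R)$ or $\mathrm{SO}^*(2n)$. In the last case $n\geq4$, so there is never a compact simple factor.

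The group $\wt\G$ preserves the symplectic form $\mathrm{Tr}_{B/\Q}(x_1^*y_2-x_2^*y_1)$ on $B^2$. Since $*$ is positive, one of $\pm J\in\wt\G(\R)$ is a complex structure polarized by this form. Thus $\wt\G$ gives a connected Shimura datum of Hodge type, in the sense of \cite[\S IV.1]{Scholze}. We write $\wt X(\wt K)$ for the resulting complex manifolds.

The upper triangular matrices form a maximal rational parabolic subgroup $\PP=\MM\NN$, with
$$\MM=\{\diag((d^*)^{-1},d)\},\qquad\NN=\left\{\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right):x=x^*\right\}.$$
We identify $\MM$ with $\G$ by means of $d$. The modulus character of $\PP$ is $d\mapsto|\mathrm{Nrd}\,d|_F^{-e}$, with $e$ as in \S\ref{doubles}.

We choose levels as follows. If $q\notin S$, Morita equivalence identifies $\wt\G$ over $\Q_q$ with the unramified group of a hyperbolic space $W\oplus W^\vee$, and $\MM$ with $\GL(W)$. Let $\wt K_q$ be the stabilizer of $\Lambda\oplus\Lambda^\vee$, where $\Lambda\subset W$ is a lattice with stabilizer $K_q$. This subgroup is hyperspecial and in good position, and for almost all $q$ we choose $\Lambda$ so that it is the stabilizer of $(\OO_B\otimes\Z_q)^2$. If $q\in S$, let $\wt K_q$ consist of the elements congruent to $1$ modulo $q^aM_2(\OO_B\cap\OO_B^*)$, for a large integer $a$. Then
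\begin{equation}\label{semidirect}
\wt K\cap\PP(\A_f)=K\ltimes K_N,
\end{equation}
where $K$ is a level for $\G$, which becomes arbitrarily small as $a$ grows. Let $\wt\TT$ be the Hecke algebra of $\wt\G$ away from $S$, over $\Z_p$, and let $\Sat:\wt\TT\to\TT$ be as in \S\ref{strata}.

\begin{lem}\label{occurs}
If $\lambda$ is interior and $a$ is large, then $\lambda\circ\Sat$ occurs in $H^*(\wt X(\wt K))$ or in $H^*_c(\wt X(\wt K))$.
\end{lem}

\begin{proof}
Let $\partial$ be the Borel--Serre boundary of $\wt X(\wt K)$. Let $Z\subset\partial$ be the part of the stratum of $\PP$ given by $g=1$ in \eqref{stratum}. It is open in $\partial$, because $\PP$ is maximal. The projection $f:Z\to X(K)$ is a bundle of compact tori, and it has a section by \eqref{semidirect}.

As $f$ is proper, a compactly supported class on $X(K)$ pulls back to a compactly supported class on $Z$, which extends by zero to $\partial$. So the image of the $\wt\TT$-equivariant map $H^*(\partial)\to H^*(Z)$ contains $f^*H^*_!(X(K))$. As $f$ has a section, $f^*$ is injective. By Lemma \ref{inflation}, $\lambda\circ\Sat$ therefore occurs in $H^*(\partial)$. Now use the exact sequence
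\[H^i(\wt X(\wt K))\to H^i(\partial)\to H^{i+1}_c(\wt X(\wt K)).\qedhere\]
\end{proof}

\subsection{Hecke polynomials}\label{polys}
Let $N=2n+1$ in case (Sp), and $N=2n$ otherwise. An unramified representation of $\wt\G(\Q_q)$ has a standard transfer to $\GL_N(F\otimes\Q_q)$; in case (U) this is the standard base change. For $w\mid q$, let $\wt P_w(X)$ be the monic polynomial over the complex spherical Hecke algebra whose roots, on any unramified representation, are $q_w^{h/2}$ times the Satake parameters of the transfer at $w$.

Consider the unnormalized induction of a representation of $\MM(\Q_q)$ with Satake parameters $s_{w,i}$. The parameters of its transfer are the $q_w^{-e/2}s_{w,i}$ and the $q_w^{e/2}s_{cw,i}^{-1}$, together with $1$ in case (Sp). The roots of $P_w$ are $\alpha_{w,i}=q_w^{(n-1)/2}s_{w,i}$. Since $h=n+e-1$, we find that
\begin{equation}\label{factor}
\Sat\wt P_w(X)=\prod_i(X-\alpha_{w,i})\prod_i\big(X-q_w^h\alpha_{cw,i}^{-1}\big)\prod_{\gamma\in C_w}(X-\gamma).
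\end{equation}
The right-hand side is defined over $\Z[1/q]$. The unnormalized Satake transform to the maximal torus is triangular, with powers of $q$ on the diagonal. Hence $\wt P_w$ is also defined over $\Z[1/q]$, and we may regard it as an element of $\wt\TT[X]$.

By \eqref{factor}, the roots of $(\lambda\circ\Sat)(\wt P_w)$ are exactly the multiset \eqref{double}.

\subsection{Three results from the literature}\label{inputs}
We use the following.

\medskip
{\em Interpolation} (Scholze \cite[Theorem IV.3.1]{Scholze}). Consider a connected Shimura datum of Hodge type, with Hodge line bundle $\omega$. Let $\wt K^p$ be contained in the principal congruence subgroup of the ambient symplectic group of some level $\geq3$ prime to $p$. Fix $b\geq1$ and an isomorphism $\C\simeq\C_p$. Give the prime-to-$p$ Hecke algebra over $\Z_p$ the weakest topology for which its representations on the spaces of holomorphic cusp forms of weight $\omega^{bj}$ and level $\wt K_p\wt K^p$ are $p$-adically continuous, for all $j\geq1$ and all $\wt K_p$. Then this algebra acts continuously on the discrete module $\varinjlim_{\wt K_p}H^i_c(\wt X(\wt K_p\wt K^p),\F_p)$.

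Our $\wt K^p$ satisfies the hypothesis when $a$ is large, because $S\neq\{p\}$. (If necessary, use Zarhin's trick to replace the symplectic space by a multiple that has a stable self-dual lattice.)

\medskip
{\em Weak transfer} (Shin \cite[Theorem 1.1.2]{Shin}, whose hypothesis is proved in \cite{HD}). Let $\pi$ be a discrete automorphic representation of an inner form of a quasi-split unitary, symplectic or special orthogonal group. Then there is an automorphic representation $\Pi$ of the corresponding group $\GL_N$ that is the standard transfer of $\pi$ at every finite place where the group and $\pi$ are unramified. The infinitesimal character of $\Pi$ is the transfer of that of $\pi$.

\medskip
{\em Galois representations in characteristic zero} (Harris, Lan, Taylor and Thorne \cite[Theorem A]{HLTT}). Fix $\C\simeq\overline\Q_p$. Let $\tau$ be a cuspidal representation of $\GL_r(\A_F)$ whose infinitesimal character, at each embedding of $F$, consists of $r$ distinct integers; that is, $\tau\otimes|\det|^{(r-1)/2}$ is regular algebraic. Then there is a representation $G_F\to\GL_r(\overline\Q_p)$ with the following property. If $F$ and $\tau$ are unramified above a prime $q\neq p$, then it is unramified at each $w\mid q$, and the eigenvalues of $\Frob_w$ are the Satake parameters of $\tau_w$.

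\subsection{Proof of Proposition \ref{second}}
By Lemma \ref{occurs} and \S\ref{polys}, it suffices to prove the following.
\begin{quote}
If $\nu:\wt\TT\to k$ occurs in $H^*_c(\wt X(\wt K))$ or in $H^*(\wt X(\wt K))$, then there is a semisimple $R:G_F\to\GL_N(k)$, unramified outside $S$, such that $R(\Frob_w)$ has characteristic polynomial $\nu(\wt P_w)$ for all $w\nmid S$.
\end{quote}

Poincar\'e duality exchanges $H^*$ with $H^*_c$, and $t(g)$ with $t(g^{-1})$. The latter operation inverts Satake parameters, and so corresponds to $R\mapsto R^\vee\otimes\epsilon^{-h}$. We may therefore assume that $\nu$ occurs in $H^*_c$.

By Lemma \ref{level}, $\ker\nu$ is the annihilator of a class in $\varinjlim_{\wt K_p}H^*_c(\wt X(\wt K_p\wt K^p),\F_p)$. By the interpolation theorem it is open. So it contains the kernel of the action of $\wt\TT$ on a finite sum of spaces of cusp forms. That action is diagonalizable and $\ker\nu$ is prime, so $\ker\nu\supset\ker\theta$ for the eigencharacter $\theta$ of a single cuspidal representation $\pi$. This $\pi$ is unramified outside $S$, and contains a holomorphic form of weight $\omega^{bj}$.

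Take $b$ large. Then $\pi_\infty$ is a holomorphic discrete series representation, and no coordinate of its Harish-Chandra parameter is zero. In particular $\pi$ is cohomological, so its Hecke eigenvalues are algebraic and $p$-integral. The ring $\theta(\wt\TT)\subset\overline\Z_p$ is integral over $\Z_p$, hence local. It follows that $\nu$ is the reduction of $\theta$, up to an automorphism of $k$. We choose $\C\simeq\overline\Q_p$ so that the Hecke eigenvalues of $\pi$ reduce exactly to $\nu$.

Let $\Pi$ be the weak transfer of $\pi$. At each embedding of $F$, its infinitesimal character consists of $N$ distinct elements of $\frac h2+\Z$. (In case (O), distinctness uses that no coordinate is zero.) The automorphic representation $\Pi\otimes|\det|^{-h/2}$ is a subquotient of a representation induced from a cuspidal representation $\tau_1\otimes\dots\otimes\tau_s$ of a Levi subgroup. Each $\tau_i$ is unramified outside $S$, and has an infinitesimal character made of distinct integers. So each has a Galois representation. On their direct sum, $\Frob_w$ has characteristic polynomial $\theta(\wt P_w)$. Its semisimplified reduction is the required $R$. \qed

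\section{Halving the double}\label{sec:twist}

We keep the assumption that $B$ has a positive involution. The idea of separating the two halves of \eqref{double} by twisting is taken from \cite[\S7]{HLTT} and \cite[\S V.3]{Scholze}. Over $k$ the argument can be made short, since every eigenvalue is a root of unity.

\subsection{Twists}
Let $\ell\neq p$ be an odd prime, and let $\psi$ be a $k$-valued Dirichlet character of order $\ell$ and prime conductor $r\notin S$. There is an idele class character $\chi$ of $F$, trivial at infinity, with $\chi(\varpi_w)=\psi(q_w)$ for $w\nmid r$. We also write $\chi$ for the character of $G_F$ with $\chi(\Frob_w)=\psi(q_w)$.

Let $\lambda$ be an eigensystem, and enlarge $S$ to $S\cup\{r\}$. By Lemma \ref{level}, $\lambda$ occurs at a level $K$ on which $\chi\circ\mathrm{Nrd}$ is trivial. Multiplying an eigenclass by the locally constant function $\chi\circ\mathrm{Nrd}$ on $X(K)$ produces an eigensystem $\lambda_\psi$ with
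$$A_w(\lambda_\psi)=\psi(q_w)A_w(\lambda).$$

\begin{prop}\label{third}
If $\lambda$ and all the $\lambda_\psi$ have doubles, then $\lambda$ is Galois.
\end{prop}

\begin{proof}
Abbreviate \eqref{double} to $A_w\sqcup A'_w\sqcup C_w$. Let $R$ be the double of $\lambda$, and let $\Delta=R(G_F)$. This is a finite group, and every element of $A_w\sqcup A'_w\sqcup C_w$ has order dividing $|\Delta|$.

We consider only characters $\psi$ with $\ell\nmid|\Delta|$ and $\chi\neq1$. Then $(R,\chi)$ has image $\Delta\times\mu_\ell$. Let $R_\psi$ be the double of $\lambda_\psi$. Since $q_{cw}=q_w$, the eigenvalues of $R_\psi(\Frob_w)$ are
\begin{equation}\label{twisted}
\psi(q_w)A_w\ \sqcup\ \psi(q_w)^{-1}A'_w\ \sqcup\ C_w.
\end{equation}
By the Chebotarev theorem, $R_\psi$ sends every element of $\ker R\cap\ker\chi$ to a unipotent matrix. Its restriction to this normal subgroup is semisimple, and hence trivial. So $R_\psi$ is a representation of $\Delta\times\mu_\ell$.

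By \eqref{twisted} and Chebotarev again, a central element $(1,z)$ with $z\neq1$ has the eigenvalue $z$ with multiplicity exactly $n$; its other eigenvalues are $z^{-1}$ and possibly $1$. The $z$-eigenspace is therefore of the form $\rho_\psi\otimes\chi$, where $\rho_\psi$ is a semisimple $n$-dimensional representation of $\Delta$. When $\psi(q_w)\neq1$, the eigenvalues of $\Frob_w$ on this eigenspace are precisely those in \eqref{twisted} whose $\ell$-primary component is $\psi(q_w)$. Thus
\begin{equation}\label{half}
\rho_\psi(\Frob_w)\text{ has eigenvalues }A_w,\quad\text{if }w\nmid S\cup\{r\}\text{ and }\psi(q_w)\neq1.
\end{equation}

Suppose that $\psi$ and $\psi'$ have different orders $\ell$ and $\ell'$. Then $(R,\chi,\chi')$ has image $\Delta\times\mu_\ell\times\mu_{\ell'}$. So each element of $\Delta$ is the image of a Frobenius element to which \eqref{half} applies for both characters, and $\rho_\psi\simeq\rho_{\psi'}$.

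Fix one $\psi$ and put $\rho=\rho_\psi$. It factors through $\Delta$, so it is unramified outside $S$. Let $w\nmid S$ be arbitrary. For a large prime $\ell'$, the integer $q_w$ is not an $\ell'$-th power in $\Q(\mu_{\ell'})$. Hence there are infinitely many primes $r'\equiv1\pmod{\ell'}$ modulo which $q_w$ is not an $\ell'$-th power. A character $\psi'$ of order $\ell'$ and conductor $r'$ has $\psi'(q_w)\neq1$. Applying \eqref{half} to $\psi'$ shows that $\rho(\Frob_w)$ has eigenvalues $A_w$.
\end{proof}

\section{Base change of degree $p$}\label{sec:smith}

In this section $B$ is arbitrary. The next proposition is cyclic base change in the sense of Treumann and Venkatesh \cite{TV}. Their main theorems are stated for semisimple groups, so we give their argument in the case that we need.

\begin{prop}\label{bc}
Let $F'/F$ be cyclic of degree $p$, and let $S'$ be the union of $S$ with the primes ramified in $F'$. For any eigensystem $\lambda$ of $B$, there is an eigensystem $\lambda'$ of $B\otimes_FF'$, defined away from $S'$, such that
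$$\lambda'(T_{w',j})=\lambda(T_{w,j})$$
whenever $w\nmid S'$ splits in $F'$ and $w'\mid w$.
\end{prop}

\begin{proof}
Let $C=\Gal(F'/F)$. We mark with a prime the objects attached to $B\otimes_FF'$. Choose a $C$-stable level $K'$, defined outside $S'$ by the order $\OO_B\otimes_{\OO_F}\OO_{F'}$. By Lemma \ref{level}, we may take it so small that $\lambda$ occurs at level $K=K'\cap\G(\A_f)$. Choose $K'_\infty\supset K_\infty$ to be $C$-stable as well. The Cartan decomposition then shows that $(\XX')^C=\XX$. Put
$$\Omega=\G(\A_f)/K\ \subset\ \Omega'=\G'(\A_f)/K'.$$

{\em Fixed points.} The group $\G'(\Q)$ acts freely on $\XX'\times\Omega'$. Hence an element that carries one $C$-fixed point to another is itself $C$-fixed, and lies in $\G(\Q)$. So $X(K)$ injects into $X'(K')^C$. Its image is a union of components, since a path in $X'(K')^C$ that is lifted from a $C$-fixed starting point remains $C$-fixed.

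By the localization theorem, restriction from $X'(K')$ to its fixed locus is an isomorphism on $C$-equivariant cohomology in degrees $i>\dim\XX'$. Fixing such an $i$, we obtain a surjection
\begin{equation}\label{res}
H^i_C(X'(K'))\twoheadrightarrow H^i_C(X(K))=\bigoplus_jH^j(X(K))\otimes H^{i-j}(C)\simeq H^*(X(K)).
\end{equation}
In terms of group cohomology, this is the restriction map
$$H^i\big(\G'(\Q)\rtimes C,\Fun(\Omega')\big)\to H^i\big(\G(\Q)\times C,\Fun(\Omega)\big).$$

{\em Hecke operators.} Let $w\nmid S'$ split in $F'$, and let $t$ be a $k$-valued spherical Hecke operator on $\GL_n(F_w)$. Its copies at the $p$ places $w'\mid w$ have a product $\mathrm Nt=\prod_{w'}t_{w'}$ that is $C$-invariant, and so acts on the source of \eqref{res}. Let $t^{(p)}$ be the function $g\mapsto t(g)^p$. We claim that \eqref{res} intertwines $\mathrm Nt$ with $t^{(p)}$.

For $x\in\Omega$ we have $(\mathrm Nt\cdot f)(x)=\sum_y\mathrm Nt(x^{-1}y)f(y)$, where $y$ ranges over $x\cdot(\GL_n(F_w)/\GL_n(\OO_w))^p$. The group $C$ permutes the $p$ factors cyclically. The terms with $y$ fixed by $C$ add up to $(t^{(p)}\cdot f|_\Omega)(x)$. Let $\Xi$ be the set of the remaining pairs $(x,y)$ with $\mathrm Nt(x^{-1}y)\neq0$. Their contribution is a map $\Fun(\Omega')\to\Fun(\Omega)$ that factors, $\G(\Q)\times C$-equivariantly, through $\Fun(\Xi)$. But $\G(\Q)\times C$ acts freely and properly on $\XX\times\Xi$. So $H^i(\G(\Q)\times C,\Fun(\Xi))$ is the cohomology of a manifold of dimension less than $i$, and it vanishes. This proves the claim.

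{\em Eigenvalues.} By the claim, the operators $\mathrm Nt$ have a common eigenvector in $H^i_C(X'(K'))$ with eigenvalues $\lambda(t^{(p)})$. By the spectral sequence
$$H^a(C,H^b(X'(K')))\Rightarrow H^{a+b}_C(X'(K')),$$
they also have one in $H^*(X'(K'))$. The space of such vectors is stable under $\TT'$, so it contains an eigenvector for some eigensystem $\mu$.

Take $t=z-T_{w,j}$ with $z\in k$ and $j\geq1$. Then $t^{(p)}=z^p-T_{w,j}$, and we obtain
$$\prod_{w'\mid w}\big(z-\mu(T_{w',j})\big)=z^p-\lambda(T_{w,j})\qquad\text{for all }z\in k.$$
Hence $\mu(T_{w',j})^p=\lambda(T_{w,j})$ for each $w'$. The Hecke module $H^*(X'(K'))$ is defined over $\F_p$, so $\lambda'=\mu^p$ is again an eigensystem, and it has the required property.
\end{proof}

We now return to the admissible extensions of \S\ref{admissible}.

\begin{lem}\label{GW}
Let $q\notin S$ be a prime, and let $E/F$ be a finite Galois extension. There is an admissible $F'$, linearly disjoint from $E$ over $F$, in which every place of $F$ above $q$ splits.
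\end{lem}

\begin{proof}
The Grunwald--Wang theorem has no exceptional case in prime degree. So there is a cyclic extension $L/F^+$ of degree $p$ with any prescribed behaviour at finitely many places. We impose the following conditions.
\begin{itemize}
\item At each finite place $v$ below a place $w$ where $\beta$ ramifies, $L_v$ is a field that does not embed in $F_w$ over $F_v^+$. This is possible because $[F_w:F^+_v]\leq2$ and $F^+_v$ has at least three quadratic extensions.
\item $L$ is totally real, unless $p=2$ and $F$ is totally real, in which case $L$ is totally imaginary.
\item The places above $q$ split in $L$.
\item Some further place, chosen to split completely in $E$, is inert in $L$.
\end{itemize}
Put $F'=FL$. The last condition gives $F'\not\subset E$. So $F'/F$ has degree $p$ and is linearly disjoint from $E$. The other properties are clear.
\end{proof}

The last step is a patching argument of a familiar kind; compare \cite{Sorensen}.

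\begin{prop}\label{fourth}
If Conjecture \ref{conj} holds for $B\otimes_FF'$ for every admissible $F'$, then it holds for $B$.
\end{prop}

\begin{proof}
Let $\lambda$ be an eigensystem of $B$. For each admissible $F'$, Proposition \ref{bc} and the hypothesis give a semisimple $\rho_{F'}:G_{F'}\to\GL_n(k)$. If $w\nmid S'$ splits in $F'$ and $w'\mid w$, then $\rho_{F'}$ is unramified at $w'$, and $\rho_{F'}(\Frob_{w'})$ has eigenvalues $A_w(\lambda)$.

For two admissible fields $F'$ and $F''$, the places of $F'F''$ that are split over $F$ have density one. By Chebotarev and Brauer--Nesbitt,
\begin{equation}\label{compatible}
\rho_{F'}|_{G_{F'F''}}\simeq\rho_{F''}|_{G_{F'F''}}.
\end{equation}

Fix an admissible $F_1$, and a finite Galois extension $E/F$ containing $F_1$ such that $\rho_{F_1}$ is trivial on $G_E$. Suppose that $F'$ is admissible and linearly disjoint from $E$. By \eqref{compatible}, $\rho_{F'}$ is trivial on $G_{EF'}$. Since $\Gal(EF'/F')\simeq\Gal(E/F)$, it extends uniquely to a semisimple representation $\rho^{F'}$ of $G_F$ that factors through $\Gal(E/F)$. Fix one such field $F_2$, and put $\rho=\rho^{F_2}$.

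Let $w\nmid S$, with residue characteristic $q$. By Lemma \ref{GW} there is an admissible $F_3$, linearly disjoint from $EF_2$, in which all places above $q$ split. The group $G_{F_2F_3}$ surjects onto $\Gal(E/F)$, so \eqref{compatible} gives $\rho\simeq\rho^{F_3}$. Thus $\rho|_{G_{F_3}}\simeq\rho_{F_3}$. The prime $q$ is unramified in $F_3$, and the decomposition groups at $w$ lie in $G_{F_3}$. Hence $\rho$ is unramified at $w$, and $\rho(\Frob_w)$ has eigenvalues $A_w(\lambda)$.
\end{proof}

All four ingredients of \S\ref{sec:proof} are now in place, and Theorem \ref{main} is proved.

\end{document}
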